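\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathsf P}
\newcommand{\cQ}{\mathsf Q}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Poi}{Poi}

\title{Recovering asymmetric communities at every average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sparse stochastic block model with two communities of relative sizes $p<1/2$ and $1-p$ and a common average degree $d$. Caltagirone, Lelarge and Miolane showed that the Kesten-Stigum bound is the threshold for community detection when $p\ge p^*=\frac12-\frac1{2\sqrt3}$. Their result holds in the limit $d\to\infty$ and rests on a conjecture checked numerically. We prove that, for assortative models, $p^*$ is the exact critical asymmetry at every fixed $d>1$. If $p\ge p^*$, detection is possible if and only if the signal is strictly above the Kesten-Stigum bound. If $p<p^*$, detection is possible strictly below the bound. For disassortative models we prove the second statement too, and we prove the first for every $d$ when $p\ge1/3$ and above an explicit degree when $p^*<p<1/3$. The impossibility results hold on all Galton-Watson trees, regular trees included. They come from a new inequality: the maximum of the Fisher information of a binary-input channel over the priors in $[p^*,1-p^*]$ is subadditive. We also prove the conjecture mentioned above.
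\end{abstract}

\section{Introduction}

The object of this paper is the following random graph.

\begin{definition}[Stochastic block model]
Let $0<p<1/2$, $d>1$ and $-\frac p{1-p}\le\theta\le1$. Put $s=\sqrt{(1-p)/p}$. The vertices $1,\dots,n$ receive independent labels $X_i\in\{1,2\}$ with $\PP(X_i=1)=p$. The spin of $i$ is $\sigma_i=s$ if $X_i=1$ and $\sigma_i=-1/s$ if $X_i=2$. Given the labels, the graph $G$ contains each pair $\{i,j\}$ independently with probability
\[
\pi_{ij}=\frac dn\,(1+\theta\sigma_i\sigma_j).
\]
\end{definition}

These are the two-community models in which both classes have average degree $d$. They are the models of Caltagirone, Lelarge and Miolane \cite{CLM}, whose parameter $1-b$ is our $\theta$. The model is assortative if $\theta\ge0$ and disassortative if $\theta<0$. We write
\[
\lambda=d\theta^2,\qquad p^*=\frac12-\frac1{2\sqrt3},
\]
so that $p^*(1-p^*)=1/6$. The Kesten-Stigum bound is $\lambda=1$. We ask when the labels can be estimated from $G$ better than by chance, as $n\to\infty$ with $p,d,\theta$ fixed.

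For communities of equal size the threshold is $\lambda=1$. This was predicted in \cite{DKMZ} and proved in \cite{MNS1,Mas,MNS2}. For unequal sizes, a partition correlated with the communities can be found efficiently when $\lambda>1$ \cite{AS} (see also \cite{BLM}), and very unbalanced communities can be found below the bound \cite{BMNN}. The value $p^*$ appears in \cite{CLM} and, for dense graphs, in \cite{BDMKLZ}. In \cite{CLM} it is shown, assuming a conjecture on the fixed points of a scalar map, that for $p\ge p^*$ and $\lambda<1$ the best performance tends to $0$ as $d\to\infty$. Lelarge and Miolane \cite{LM} then computed the threshold for every $p$, again as $d\to\infty$. From a non-rigorous expansion of the cavity equations, Ricci-Tersenghi, Semerjian and Zdeborov\'a \cite{RSZ} predicted that the critical asymmetry does not depend on the degrees.

The closest results at finite degree concern reconstruction on trees. Borgs, Chayes, Mossel and Roch \cite{BCMR} proved that the Kesten-Stigum bound is tight for channels close enough to symmetric. On the $d$-ary tree, Liu and Ning \cite{LN} proved that it is not tight if $p<p^*$, and that it is tight if $p>p^*$ and $d$ exceeds an unspecified constant $D(p)$. For Potts models, the large degree results of \cite{Sly,MSS} were recently extended to all degrees, for three states and for four ferromagnetic states \cite{OAI3,OAI4}. Gu \cite{Gu} obtained results at all degrees for symmetric binary models on hypertrees. These Potts and hypertree models are symmetric in the labels, and they do not include ours.

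We remove the large degree assumption.

\begin{theorem}\label{th:main}
Fix $d>1$ and $0<p<1/2$.
\begin{itemize}
\item[(i)] Suppose that $p\ge p^*$ and $\theta\ge0$, or that $p\ge1/3$ and $\theta$ is arbitrary. Then community detection is solvable if and only if $\lambda>1$.
\item[(ii)] Suppose that $p<p^*$. Then there is $\tau=\tau(p,d)>0$ such that community detection is solvable whenever $\lambda\ge1-\tau$.
\end{itemize}
\end{theorem}

So at each $d>1$, the Kesten-Stigum bound is the threshold of the assortative model exactly when $p\ge p^*$. This proves the prediction of \cite{RSZ} for assortative block models. To our knowledge both parts are new. Part (i) covers small degrees and the endpoint $p=p^*$, which \cite{LN} does not reach even on trees. Part (ii) is a statement about the graph, and it does not follow from reconstruction on the tree. The disassortative case is not completely settled: for $p^*\le p<1/3$ we obtain the threshold only when $p>p^*$ and $d$ exceeds an explicit bound.

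The proof of impossibility follows a classical plan \cite{EKPS,BCMR,FK}. One looks for a measure of information that is subadditive over the children of a vertex and contracts by $\theta^2$ along an edge. The $\chi^2$-information at the stationary prior, used in \cite{BCMR}, contracts correctly but is not subadditive on all channels when $p\neq1/2$. Our main observation is that its maximum over a suitable interval of priors has both properties. Comparing $\chi^2$-divergences at all priors is familiar from the less noisy order \cite{MP}. What is new is the subadditivity and its sharp range.

Section~\ref{sec:cd} defines solvability and states our result on the conjecture of \cite{CLM}. Sections~\ref{sec:pos} and~\ref{sec:neg} state the positive and negative results for graphs, and Section~\ref{sec:trees} states the results for trees. The proofs for trees are in Section~\ref{sec:cavity}. Section~\ref{sec:sbm} transfers them to graphs.

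\section{Community detection at fixed average degree}\label{sec:cd}

We measure performance as in \cite{CLM}. An estimator $T(G)\in\{1,2\}^n$ has rescaled success probability
\begin{align}
P_{succ}(T)&=\frac1n\sum_{i=1}^n\big(\PP(T_i=1\mid X_i=1)+\PP(T_i=2\mid X_i=2)-1\big)\nonumber\\
&=\frac1{n\sqrt{p(1-p)}}\sum_{i=1}^n\E\big[\sigma_i\,1\{T_i=1\}\big].\label{eq:psucc}
\end{align}
Since $\E\sigma_i=0$, this is maximized, even among randomized estimators, by the estimator $T^{opt}$ that outputs $1$ when $\E[\sigma_i\mid G]\ge0$. Its performance is
\begin{equation}\label{eq:popt}
P_{succ}(T^{opt})=\frac{\E\,\big|\E[\sigma_1\mid G]\big|}{2\sqrt{p(1-p)}} .
\end{equation}

\begin{definition}
Community detection is \emph{solvable} if $\liminf_{n\to\infty}P_{succ}(T^{opt})>0$.
\end{definition}

The large degree analysis of \cite{CLM} is expressed through the function
\[
\Phi(\mu)=\frac{\lambda}{(1-p)^2}\,\E\Big[\frac1{p+(1-p)e^{\sqrt\mu Z-\mu/2}}-1\Big],\qquad \mu\ge0,\quad Z\sim\mathcal N(0,1),
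\]
which is called $G$ there. The spinodal curve $\lambda_{sp}(p)$ is the supremum of the $\lambda$ for which $0$ is the only fixed point of $\Phi$. Items (i)--(iii) below are the conjecture on which the results of \cite{CLM} depend.

\begin{theorem}\label{th:conj}
Let $\lambda>0$. If $p\ge p^*$, then $\Phi''<0$ on $(0,\infty)$. If $p<p^*$, then $\Phi''$ has a single zero in $(0,\infty)$, where it passes from positive to negative. Consequently:
\begin{itemize}
\item[(i)] If $\lambda>1$, then $\Phi$ has exactly two fixed points. The point $0$ is unstable and the positive one is stable.
\item[(ii)] If $p\ge p^*$, then $\lambda_{sp}(p)=1$.
\item[(iii)] If $p<p^*$, then $\lambda_{sp}(p)<1$. For $\lambda_{sp}(p)<\lambda<1$ there are exactly three fixed points $0<\beta<\alpha$, and only $\beta$ is unstable.
\end{itemize}
\end{theorem}

For $p>p^*$, the inequality behind (ii) already appears in \cite{LN}. We have not found a proof of the exact count of fixed points in the literature. Theorem~\ref{th:conj} is not used in the proof of Theorem~\ref{th:main}.

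\section{Reconstructability near the Kesten-Stigum bound}\label{sec:pos}

\begin{proposition}\label{prop:pos}
Community detection is solvable if $\lambda>1$. If $p<p^*$, there is $\tau=\tau(p,d)>0$ such that it is also solvable for $1-\tau\le\lambda\le1$, for either sign of $\theta$.
\end{proposition}

The first sentence is known up to the naming of the two communities \cite{AS}. Our argument covers it at no extra cost and also finds the correct names, as \eqref{eq:psucc} requires.

The second sentence comes from comparing two scales. At distance $\tau$ below the bound, revealing a fraction of order $\tau^2$ of the labels lets belief propagation reach an accuracy that does not depend on $\tau$. We try all possible values of these labels, and we identify a good guess by testing on a fraction $\tau$ of the edges, kept aside. Since $\tau^2\ll\tau$, the test survives a union bound over the guesses. The procedure takes exponential time. Exhaustive search is the usual way of crossing the bound \cite{AS,BMNN}, and it is combined with edge splitting and belief propagation in \cite{CMSW}. Guessing variables to keep belief propagation going is the idea of the Maxwell decoder \cite{MMU}.

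\section{Non-reconstructability up to the Kesten-Stigum bound}\label{sec:neg}

\begin{proposition}\label{prop:neg}
Assume one of the following:
\begin{itemize}
\item[(a)] $\lambda\le1$, $p\ge p^*$ and $\theta\ge0$;
\item[(b)] $\lambda\le1$ and $p\ge1/3$;
\item[(c)] $\lambda\le1$, $p>p^*$ and $|\theta|\le\dfrac{p-p^*}{1-p^*-p}$;
\item[(d)] $p<p^*$, $\theta\ge0$ and $\lambda\le\theta+(1-\theta)\,p/p^*$.
\end{itemize}
Then $P_{succ}(T^{opt})\to0$ as $n\to\infty$. Moreover $\frac1n\sum_i\xi_i\sigma_i\to0$ in probability for every estimator $\xi(G)\in[-1,1]^n$, so the communities cannot be found even up to their names.
\end{proposition}

Theorem~\ref{th:main} follows from Propositions~\ref{prop:pos} and~\ref{prop:neg}. By (c), the threshold is also $\lambda=1$ in the disassortative model with $p^*<p<1/3$, provided that
\[
d\ge\Big(\frac{1-p^*-p}{p-p^*}\Big)^2 .
\]
For $p<p^*$ we do not determine the threshold. In the assortative case, (d) and Proposition~\ref{prop:pos} place it in $[p/p^*,1)$ at every degree.

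\section{Reconstruction on trees}\label{sec:trees}

Let
\[
R=\begin{pmatrix}p+\theta(1-p)&(1-\theta)(1-p)\\(1-\theta)p&1-p+\theta p\end{pmatrix}.
\]

\begin{definition}[Labeled Galton-Watson tree]
Draw a Galton-Watson tree whose offspring number $L$ has mean $d$. Give the root the label $1$ with probability $p$, and propagate the labels along the edges with the transition matrix $R$. The observation at depth $r$ consists of the first $r$ generations of the tree and the labels of generation $r$. Let $\Delta_r$ be the total variation distance between its laws given the two possible root labels. Reconstruction is \emph{solvable} if $\liminf_r\Delta_r>0$.
\end{definition}

The block model converges locally to this tree with $L\sim\Poi(d)$. We use the following standard form of this fact \cite[Chapter~3]{vdH}. Let $f$ be a bounded function of the labeled ball of a fixed radius, where the vertices may also carry i.i.d.\ binary marks. Then the average of $f$ over the vertices of $G$ converges in probability to the expectation of $f$ at the root of the tree.

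\begin{theorem}\label{th:tree}
Let $L$ have any distribution with mean $d>1$. Under any of the conditions (a)--(d) of Proposition~\ref{prop:neg}, $\Delta_r\to0$.
\end{theorem}

Taking $L$ constant gives the $d$-ary tree for every $d\ge2$. In the other direction, Proposition~\ref{prop:pos} and Lemma~\ref{lem:transfer} below show that on Poisson trees with $p<p^*$, reconstruction is solvable for $\lambda\ge1-\tau$.

\section{Cavity method on trees}\label{sec:cavity}

\subsection{The cavity recursions}

A \emph{channel} is a pair $\cP=(P_1,P_2)$ of probability measures, the laws of an observation given each label. It is \emph{trivial} if $P_1=P_2$. Two conditionally independent observations form the channel $\cP\star\cQ=(P_1\otimes Q_1,P_2\otimes Q_2)$. An observation of a child, seen from its parent, forms the channel
\[
R\cP=(R_{11}P_1+R_{12}P_2,\ R_{21}P_1+R_{22}P_2).
\]
For a prior $u\in(0,1)$ and a closed interval $J\subset(0,1)$, set $P^u=uP_1+(1-u)P_2$ and
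\[
F_\cP(u)=\int\frac{(dP_1-dP_2)^2}{dP^u},\qquad \|\cP\|_J=\max_{u\in J}F_\cP(u).
\]
Thus $F_\cP$ is the Fisher information of the family $(P^u)$. It is convex in $u$, so the maximum is attained at an endpoint of $J$. By Cauchy-Schwarz, $D_{TV}(P_1,P_2)\le\frac12\sqrt{F_\cP(u)}$. Directly from the definition,
\begin{equation}\label{eq:edge}
F_{R\cP}(u)=\theta^2F_\cP\big(p+\theta(u-p)\big),\qquad F_\cP(v)\le\frac uv\,F_\cP(u)\quad\text{for }v\le u .
\end{equation}
The inequality holds because $P^v\ge\frac vuP^u$.

Now fix a prior $u\le1/2$, which need not be $p$. In this subsection and the next, put
\[
s=\sqrt{\frac{1-u}u},\qquad \kappa=s-\frac1s,\qquad V(x)=(1+sx)(1-x/s)=1+\kappa x-x^2 .
\]
Then $\kappa^2=\frac1{u(1-u)}-4$, so $\kappa^2>2$ exactly when $u<p^*$. The spin $\sigma\in\{s,-1/s\}$ has mean $0$, variance $1$ and third moment $\kappa$ under this prior.

The \emph{message} of $\cP$ is the posterior mean $x$ of $\sigma$, viewed as a random variable under $P^u$. It is centered and takes values in $[-1/s,s]$, where $V\ge0$. Bayes' rule gives $dP_1/dP^u=1+sx$ and $dP_2/dP^u=1-x/s$. Hence, for $0<v<1$,
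\begin{equation}\label{eq:fisher}
u(1-u)F_\cP(v)=\E\frac{x^2}{1+cx},\qquad c=\frac{v-u}{\sqrt{u(1-u)}},
\end{equation}
and $1+cx>0$ on $[-1/s,s]$.

Let $x$ and $y$ be independent, with the laws of the messages of $\cP$ and $\cQ$. Under the prior $u$, the joint observation has density $1+xy$ with respect to $P^u\otimes Q^u$. So the message $z$ of $\cP\star\cQ$ satisfies, as in \cite{BCMR},
\begin{equation}\label{eq:merge}
\E f(z)=\E\big[(1+xy)f(x\star y)\big],\qquad x\star y=\frac{x+y+\kappa xy}{1+xy}.
\end{equation}
We have $1+xy=0$ only when $\{x,y\}=\{s,-1/s\}$, and there all such integrands are set to $0$. For continuous $f$ the integrand in \eqref{eq:merge} is then continuous.

Write $M=\E x^2$ and $U=\E[x^2(\kappa-x)]$, and use primes for the same quantities computed from $y$.

\begin{lemma}\label{lem:moments}
We have
\begin{equation}\label{eq:exact}
\E z^2=M+M'+UU'-MM'-\E\,\frac{x^2y^2V(x)V(y)}{1+xy}.
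\end{equation}
Moreover, for a constant $C$ depending only on $u$,
\begin{align}
\big|\E z^2-M-M'-(\kappa^2-2)MM'\big|&\le C\,\E\big[x^2y^2(|x|+|y|)\big],\label{eq:m2}\\
\E z^4&\le\E x^4+\E y^4+CMM'.\label{eq:m4}
\end{align}
\end{lemma}

\begin{proof}
The function $V$ is the product of the two likelihood ratios, so $V(x\star y)=V(x)V(y)/(1+xy)^2$. Therefore
\[
1-\E z^2=\E V(z)=\E\frac{V(x)V(y)}{1+xy}.
\]
Insert $\frac1{1+xy}=1-xy+\frac{x^2y^2}{1+xy}$, and use $\E V(x)=1-M$ and $\E[xV(x)]=U$. This gives \eqref{eq:exact}.

By \eqref{eq:exact}, $\E z^2-M-M'=\E[x^2y^2K(x,y)]$ with
\[
K(x,y)=(\kappa-x)(\kappa-y)-1-(1+xy)V(x\star y).
\]
This function is bounded, is smooth near the origin, and equals $\kappa^2-2$ there. This gives \eqref{eq:m2}.

For $|xy|\le1/2$ we have $(1+xy)^{-3}=1-3xy+O(x^2y^2)$. So for some polynomial $\chi$,
\[
(1+xy)(x\star y)^4=x^4+y^4+x\chi(y)+y\chi(x)+O(x^2y^2).
\]
The estimate extends to $|xy|>1/2$ because every term is bounded. Since $x$ and $y$ are independent and centered, \eqref{eq:m4} follows.
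\end{proof}

\subsection{Subadditivity over an interval of priors}

Call an interval \emph{good} if it is $[p^*,1-p^*]$, or $[\frac14,\frac12]$, or $[u,\frac12]$ with $\frac3{10}\le u\le\frac12$. The first is the main one. The others are needed only for condition (b).

\begin{proposition}\label{prop:sub}
If $J$ is good, then for all channels
\[
\|\cP\star\cQ\|_J\le\|\cP\|_J+\|\cQ\|_J .
\]
The inequality is strict unless $\cP$ or $\cQ$ is trivial.
\end{proposition}

\begin{proof}
If one channel is trivial there is equality, so assume that neither is. Then each message takes both signs with positive probability.

It suffices to bound $F_{\cP\star\cQ}$ at the endpoints of $J$. Exchanging the two labels exchanges $p^*$ and $1-p^*$. So it is enough to prove
\begin{equation}\label{eq:goal}
F_{\cP\star\cQ}(u)<\max\{F_\cP(u),F_\cP(v)\}+\max\{F_\cQ(u),F_\cQ(v)\}
\end{equation}
in the following three cases, where $c$ is as in \eqref{eq:fisher}.
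\begin{center}
\begin{tabular}{llllll}
I: & $u=p^*$, & $v=1-p^*$, & $\kappa=\sqrt2$, & $c=\sqrt2$, & $s<2$;\\
II: & $u=1/4$, & $v=1/2$, & $\kappa=2/\sqrt3$, & $c=1/\sqrt3$, & $s=\sqrt3$;\\
III: & $3/10\le u\le1/2$, & $v=1/2$, & $0\le\kappa<1$, & $c=\kappa/2$, & $s<2$.
\end{tabular}
\end{center}
Case III with $u=1/2$ handles the endpoint $1/2$. Define
\[
g(x)=\frac{-cx}{1+cx},\qquad w(x)=\frac{V(x)}{1+x^2/2},\qquad D=\max\{0,\E[x^2g(x)]\},\qquad W=\E[x^2w(x)].
\]
Note that $w\ge0$, and that $g(x)\ge-cx$ with strict inequality when $cx\ne0$.

By \eqref{eq:fisher}, the claim \eqref{eq:goal} reads $\E z^2<M+D+M'+D'$. Since $1+xy\le(1+x^2/2)(1+y^2/2)$, the last expectation in \eqref{eq:exact} is at least $WW'$. It therefore remains to prove
\begin{equation}\label{eq:goal2}
UU'<MM'+WW'+D+D'.
\end{equation}

\medskip\noindent\emph{Step 1: a universal bound on $U$.} On $[-1/s,s]$ we have $(x+1/s)(x-s/2)^2\ge0$. Expanding gives $x^2(\kappa-x)\le s/4+(s^2/4-1)x$. Hence
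\begin{equation}\label{eq:Umax}
U\le s/4 .
\end{equation}

\medskip\noindent\emph{Step 2: a bound on $U$ in terms of $M$, $W$ and $D$.} We find $\phi\in[0,\pi/4]$ and $0<\Lambda\le4/s$, not depending on the channel, such that
\begin{equation}\label{eq:cone}
-B<U<B+\Lambda D,\qquad\text{where } B=M\cos\phi+W_0\sin\phi,\quad W_0=\min\{W,M\tan\phi\}.
\end{equation}

In case III take $\phi=0$ and $\Lambda=2$, so that $B=M$. Since $2g(x)\ge-\kappa x$ and $x\ge-1$,
\[
\kappa-x-1-2g(x)\le(\kappa-1)(1+x)\le0,
\]
and the last inequality is strict for $x>0$. Also $\kappa-x\ge-1/s\ge-1$, and $\kappa-x>-1$ for $x<0$. Multiplying by $x^2$ and taking expectations gives \eqref{eq:cone}.

In cases I and II take $\cos\phi=1/\kappa$ and $\Lambda=\kappa^2/c$. Then $\Lambda=\sqrt2<4/s$ in case I, and $\Lambda=4/\sqrt3=4/s$ in case II. The lower bound holds because $U\ge-M/s>-M/\kappa\ge-B$. For the upper bound, note that
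\[
B=\min\{M/\cos\phi,\ M\cos\phi+W\sin\phi\}.
\]
We treat the two terms in turn. First, $\kappa-x<\kappa+g(x)/c$ for $x\ne0$, and $1/c\le\Lambda$. Thus $U<M/\cos\phi+\Lambda D$.

For the second term we use
\[
w(x)=1+\kappa x-\frac{x^2(3+\kappa x)}{2+x^2},\qquad g(x)=-cx+\frac{c^2x^2}{1+cx}.
\]
In the following combination the constant and linear terms cancel:
\begin{equation}\label{eq:key}
1+(\kappa^2-1)w(x)+\frac{\kappa^3}c\,g(x)-\kappa(\kappa-x)=\frac{x^2N}{(1+cx)(2+x^2)},
\end{equation}
where $N=\kappa^3c\,(2+x^2)-(\kappa^2-1)(3+\kappa x)(1+cx)$. With $t=cx$,
\[
N=t^2-4t+5\ \text{ in case I},\qquad N=\tfrac19(18t^2-15t+7)\ \text{ in case II}.
\]
Both discriminants are negative, so \eqref{eq:key} is positive for $x\neq0$. Multiply it by $x^2/\kappa$ and take expectations. Since $0\le\kappa^2-1\le1$, we have $(\kappa^2-1)/\kappa\le\sqrt{\kappa^2-1}/\kappa=\sin\phi$. We obtain $U<M\cos\phi+W\sin\phi+\Lambda D$, which completes the proof of \eqref{eq:cone}.

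\medskip\noindent\emph{Step 3: conclusion.} We have
\[
MM'+W_0W_0'-BB'=(M\sin\phi-W_0\cos\phi)(M'\sin\phi-W_0'\cos\phi)\ge0,
\]
so $0<BB'\le MM'+WW'$. If $UU'\le0$, then \eqref{eq:goal2} is clear. If $U$ and $U'$ are both negative, then $UU'<BB'$ by \eqref{eq:cone}. If both are positive, let $U_0=\max\{0,U-\Lambda D\}$, which lies in $[0,B)$, and define $U_0'$ likewise. By \eqref{eq:Umax},
\[
UU'=U_0U_0'+(U-U_0)U'+U_0(U'-U_0')<BB'+\frac{\Lambda s}4(D+D')\le BB'+D+D'.
\]
This proves \eqref{eq:goal2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tree}]
We first find a good interval $J$ and a number $\eta\le1/d$ such that
\begin{equation}\label{eq:contract}
\|R\cP\|_J\le\eta\,\|\cP\|_J\qquad\text{for every channel }\cP .
\end{equation}
By \eqref{eq:edge}, $\eta=\theta^2$ works if the map $u\mapsto p+\theta(u-p)$ sends $J$ into itself.

Under (a), this is true for $J=[p^*,1-p^*]$. So in (b) and (c) we may assume $\theta<0$. Under (c), the same $J$ works, because $|\theta|(1-p^*-p)\le p-p^*$ and $|\theta|(p-p^*)\le1-p^*-p$.

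Under (b) with $p\ge2/5$, take $J=[2p-\frac12,\frac12]$, which is centered at $p$. Under (b) with $1/3\le p\le2/5$, take $J=[\frac14,\frac12]$. Since $|\theta|\le p/(1-p)$, it suffices that
\[
p\,(\tfrac12-p)\le(1-p)(p-\tfrac14)\qquad\text{and}\qquad p\,(p-\tfrac14)\le(1-p)(\tfrac12-p).
\]
These are equivalent to $p\ge1/3$ and $p\le2/5$ respectively.

Under (d), take $J=[p^*,1-p^*]$. Its image lies in $[v,1-p^*]$, where $v=p+\theta(p^*-p)\le p^*$. Both parts of \eqref{eq:edge} together give \eqref{eq:contract} with $\eta=\theta^2p^*/v$. The condition $d\eta\le1$ is exactly the bound on $\lambda$ in (d).

Now let $\cP_r$ be the channel from the root label to the observation at depth $r$, and let $\cQ_r=R\cP_r$. The channel $\cP_{r+1}$ draws $L$ independently of the label, reveals it, and applies $\cQ_r^{\star L}$. Hence $F_{\cP_{r+1}}=\E F_{\cQ_r^{\star L}}$. Put
\[
\Gamma(\cQ)=2\|\cQ\|_J-\|\cQ\star\cQ\|_J\ge0 .
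\]
Proposition~\ref{prop:sub} and \eqref{eq:contract} give
\begin{equation}\label{eq:rec}
\|\cP_{r+1}\|_J\le d\,\|\cQ_r\|_J-\PP(L\ge2)\,\Gamma(\cQ_r)\le\|\cP_r\|_J-\PP(L\ge2)\,\Gamma(\cQ_r).
\end{equation}
We have $\|\cP_0\|_J<\infty$, and $\PP(L\ge2)>0$ because $d>1$. So $\Gamma(\cQ_r)\to0$.

Describe each channel by the law $\nu$ of its message at the prior $1/2$. The centered laws on $[-1,1]$ form a weakly compact set, and each of them arises from the channel $((1+x)\nu,(1-x)\nu)$. By \eqref{eq:fisher} and \eqref{eq:merge}, both $\|\cQ\|_J$ and $\Gamma(\cQ)$ are continuous functions of $\nu$. Every limit point of $(\cQ_r)$ thus has $\Gamma=0$, and is trivial by the strict part of Proposition~\ref{prop:sub}. Hence $\|\cQ_r\|_J\to0$. By \eqref{eq:rec}, $\|\cP_r\|_J\to0$, and so $\Delta_r\to0$.
\end{proof}

\subsection{Revealing a few labels}

From now on the prior is $u=p$. Consider the labeled tree with $\Poi(d')$ offspring, where $0<d'\le d$, and put $\lambda'=d'\theta^2$. Each vertex, including the root, reveals its label independently with probability $q\in(0,1)$. Let $m$ be the second moment of the posterior mean of the root spin, given the whole tree and all revealed labels. The next lemma is a moment expansion of the type used in \cite{Sly,LN,RSZ}, with the revealed labels added.

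\begin{lemma}\label{lem:seed}
\begin{itemize}
\item[(i)] There is $C=C(p,d)>0$ such that $m\ge(\lambda'-1)/C$ for every $q$.
\item[(ii)] Let $p<p^*$ and $A=(\kappa^2-2)/4>0$. There is $m_0=m_0(p,d)>0$ with the following property. If $0<\tau\le m_0$, $\theta^2\le1/d$, $\lambda'\ge1-3\tau$ and $q=5\tau^2/A$, then $m>m_0$.
\end{itemize}
\end{lemma}

\begin{proof}
All constants depend only on $p$ and $d$. Let $x$ be the posterior mean in the definition of $m$, and let $m_4=\E x^4$. The conditional mean of a parent's spin, given the spin $\sigma$ of a child, is $\theta\sigma$. So each child sends its parent a message distributed as $\theta x$.

Let $M_k(t)$ be the $k$th moment of the message obtained by merging $\Poi(t)$ such children, for $0\le t\le d'$. Conditioning on whether the root is revealed,
\begin{equation}\label{eq:fp}
m=q+(1-q)M_2(d'),\qquad m_4=q\,\E\sigma^4+(1-q)M_4(d').
\end{equation}
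Since $M_2\le1$, this gives $m\ge q>0$ and $m-M_2(d')\ge q(1-m)\ge0$.

The derivative $\dot M_k(t)$ is the change in the $k$th moment caused by merging one more child. Lemma~\ref{lem:moments} therefore gives
\[
|\dot M_2-\theta^2m|\le CM_2\,m,\qquad \dot M_4\le\theta^4m_4+CM_2\,m .
\]
Using $M_2\le1$ we first get $M_2(t)\le Cm$, and then
\begin{equation}\label{eq:crude}
|M_2(t)-t\theta^2m|\le Cm^2,\qquad M_4(t)\le t\theta^4m_4+Cm^2 .
\end{equation}
In particular $m\ge M_2(d')\ge\lambda'm-Cm^2$, which proves (i).

For (ii), suppose that $m\le m_0\le1/2$. Then
\[
q/2\le m-M_2(d')\le3\tau m+Cm^2 .
\]
Since $d'\theta^4\le1/d<1$, equations \eqref{eq:fp} and \eqref{eq:crude} give $m_4\le C(q+m^2)\le Cm(\tau+m)$. By \eqref{eq:crude}, a bound of the same form holds for $M_4(t)$. By Cauchy-Schwarz, the third absolute moments of the child message and of the merged message are at most $Cm\sqrt{\tau+m}$. Now \eqref{eq:m2} and \eqref{eq:crude} yield
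\[
\dot M_2(t)\ge\theta^2m+(\kappa^2-2)\,t\theta^4m^2-Cm^2\sqrt{\tau+m}.
\]
Integrating over $[0,d']$,
\[
M_2(d')\ge\lambda'm+\big(2A\lambda'^2-C\sqrt{\tau+m}\big)m^2\ge(1-3\tau)m+Am^2,
\]
provided $m_0$ is small enough. Hence
\[
3\tau m\ge q/2+Am^2\ge m\sqrt{2Aq}=\sqrt{10}\,\tau m,
\]
which is a contradiction.
\end{proof}

\subsection{Gaussian limit}

We count the sign changes of $\Phi''$ by the variation diminishing method \cite{Kar}.

\begin{proof}[Proof of Theorem~\ref{th:conj}]
Let $h=\frac12\log\frac{1-p}p$ and $\gamma=\cosh^2h=\frac1{4p(1-p)}$. Then $\gamma>1$, and $p\ge p^*$ means $\gamma\le3/2$. If $\ell\sim\mathcal N(-\mu/2,\mu)$, then
\[
\Phi(\mu)=\frac\lambda{p(1-p)}\Big(1-\E\frac{e^\ell}{p+(1-p)e^\ell}\Big).
\]
The law of $\ell$ has density $e^{-\ell/2-\mu/8}$ with respect to $\mathcal N(0,\mu)$. Thus
\[
\Phi(4t)=\frac\lambda{p(1-p)}\big(1-H(t)\cosh h\big),\qquad H(t)=e^{-t/2}\,\E\sech(h+\sqrt tZ).
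\]
We have $\sech''=\sech-2\sech^3$ and $(\sech^3)''=9\sech^3-12\sech^5$. The heat equation then gives
\[
H'(t)=-e^{-t/2}\,\E\sech^3(h+\sqrt tZ),\qquad H''(t)=-2e^{-t/2}\,\E\varphi(h+\sqrt tZ),
\]
where $\varphi=2\sech^3-3\sech^5$. So $\Phi$ is increasing and bounded, with $\Phi(0)=0$ and $\Phi'(0)=\lambda$. Moreover $\Phi''(4t)$ has the sign of
\[
\int_0^\infty k(z)e^{-z^2/(2t)}dz,\qquad k(z)=\varphi(h+z)+\varphi(h-z).
\]
Note that $\int_0^\infty k=\int_{\mathbb R}\varphi=\pi-9\pi/8<0$.

Put $y=\sinh^2z$. The numbers $\cosh(h+z)$ and $\cosh(h-z)$ have product $a=\gamma+y$, and the square of their sum is $b=4\gamma(1+y)$. Hence $k(z)=\sqrt b\,a^{-5}\,\Pi(y)$, where
\begin{align*}
\Pi(y)&=2a^2(b-3a)-3(b^2-5ab+5a^2)\\
&=(8\gamma-6)y^3-(32\gamma^2-50\gamma+15)y^2+2\gamma(\gamma-1)(4\gamma-15)y+\gamma^2(2\gamma-3).
\end{align*}

Suppose $\gamma\le3/2$. The leading coefficient is positive, the linear one is negative, and the constant one is nonpositive. By Descartes' rule, $k$ changes sign exactly once on $(0,\infty)$, from negative to positive, at some $z_1$. Then
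\[
\int_0^\infty k(z)e^{-z^2/(2t)}dz\le e^{-z_1^2/(2t)}\int_0^\infty k<0,
\]
so $\Phi''<0$.

Suppose $\gamma>3/2$. Now $\Pi(0)>0$, so $\Pi$ has a negative root. It also takes a negative value on $(0,\infty)$, because $\int k<0$. Hence $k$ has signs $+,-,+$ on $(0,\infty)$, with zeros $z_1<z_2$. Let
\[
I(\omega)=\int_0^\infty k(z)e^{-\omega(z^2-z_1^2)}dz,
\]
which has the sign of $\Phi''(2/\omega)$. The derivative of $e^{\omega(z_2^2-z_1^2)}I'(\omega)$ is
\[
\int_0^\infty k(z)(z^2-z_1^2)(z^2-z_2^2)e^{-\omega(z^2-z_2^2)}dz>0 .
\]
So $I'$ changes sign at most once, and only from negative to positive. We have $I(0)<0$, and $I(\omega)>0$ for large $\omega$ because $\varphi(h)>0$. Thus $I$ has exactly one zero, which proves the claim about $\Phi''$.

Finally, let $\rho(\mu)=\Phi(\mu)/(\lambda\mu)$. It does not depend on $\lambda$, and it satisfies $\rho(0+)=1$, $\rho(\infty)=0$ and $(\mu^2\rho')'=\mu\Phi''/\lambda$. If $p\ge p^*$, it follows that $\rho'<0$. If $p<p^*$, then $\rho'$ is positive up to a single point and negative after it. The positive fixed points of $\Phi$ are the solutions of $\rho=1/\lambda$, and at such a point $\Phi'-1$ has the sign of $\rho'$. In particular $\lambda_{sp}=1/\sup\rho$, and (i)--(iii) follow.
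\end{proof}

\section{Proofs for the stochastic block model}\label{sec:sbm}

\subsection{Upper bound}

The following comparison with the tree is the argument of \cite{MNS1}, adapted to unequal communities.

\begin{lemma}\label{lem:transfer}
Let $\Delta_r$ refer to the tree with $\Poi(d)$ offspring. For every $r\ge1$ and every estimator $\xi(G)\in[-1,1]^n$,
\[
\limsup_{n\to\infty}P_{succ}(T^{opt})\le\Delta_r,\qquad \limsup_{n\to\infty}\E\Big(\frac1n\sum_i\xi_i\sigma_i\Big)^2\le s\,\Delta_r .
\]
\end{lemma}

\begin{proof}
Let $B_i$ be the set of vertices at distance less than $r$ from $i$. Let $\mathcal F_i$ be generated by $G$ and the labels outside $B_i$. Given $\mathcal F_i$, the law of the labels in $B_i$ is proportional to their prior times
\[
\prod_{\{j,k\}\in G}(1+\theta\sigma_j\sigma_k)\prod_{\{j,k\}\notin G}(1-\pi_{jk}),
\]
where both products run over the pairs that meet $B_i$.

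With probability tending to $1$, the ball of radius $r$ around $i$ is a tree with at most $\log n$ vertices, and $|\sum_{k\notin B_i}\sigma_k|\le n^{2/3}$. On this event the logarithm of the second product is $-d|B_i|+O(n^{-1/3}\log n)$, uniformly in the labels of $B_i$. The prior times the first product is proportional to the posterior law on the tree, given the labels at depth $r$. So $\E[\sigma_i\mid\mathcal F_i]$ is within $o(1)$ of the corresponding message on the tree. By local convergence and \eqref{eq:popt} applied to the tree,
\[
\E\,\big|\E[\sigma_i\mid\mathcal F_i]\big|\longrightarrow2\sqrt{p(1-p)}\,\Delta_r\le\Delta_r .
\]
The first claim follows from \eqref{eq:popt} and Jensen's inequality.

For the second claim, expand the square. The pairs with $j\in B_i$ contribute $o(1)$. For the other pairs, $\xi_i\xi_j\sigma_j1\{j\notin B_i\}$ is $\mathcal F_i$-measurable and bounded by $s$. So each of them contributes at most $s\,\E|\E[\sigma_i\mid\mathcal F_i]|/n^2$.
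\end{proof}

Proposition~\ref{prop:neg} follows from Theorem~\ref{th:tree} by letting $r\to\infty$.

\subsection{Lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
We may assume $\lambda\ge1/2$, so that $\theta^2\ge1/(2d)$. The construction uses parameters $\tau\in(0,1/3)$, $q\in(0,1)$ and $m_0>0$, which are chosen in Step 4. We require that $m>m_0$, where $m$ is the quantity of Lemma~\ref{lem:seed} for $d'=(1-2\tau)d$.

Place each edge of $G$ independently in $G_1$, $G_2$ or $G_3$, with probabilities $1-2\tau$, $\tau$ and $\tau$. Then $G_1$ is a block model with average degree $d'$. Draw a set $S$ that contains each vertex independently with probability $q$. With high probability $|S|\le2qn$ and $G$ has at most $dn$ edges. For $\xi\in\mathbb R^n$, write $\delta(\xi)=\frac1n\sum_i\xi_i\sigma_i$.

\medskip\noindent\emph{Step 1: a list of candidates.} By martingale convergence, there is an $r$ such that the posterior mean $x_r$ of the root spin, computed from the first $r$ generations and their revealed labels, satisfies $\E x_r^2>m_0$.

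For each labeling of $S$ and each vertex $i$, compute this posterior mean on the ball of radius $r$ around $i$ in $G_1$, treating the labeling of $S$ as revealed. Use the value $0$ if the ball is not a tree or if the labeling has probability zero on it. Subtract from the resulting vector its average. This gives at most $2^{|S|}$ candidates $\xi$, all determined by $(G_1,S)$, with $\sum_i\xi_i=0$ and $|\xi_i|\le2s$.

Consider the candidate that comes from the true labels. By local convergence, and since $\frac1n\sum_i\sigma_i\to0$, its value of $\delta$ tends in probability to $\E[x_r\sigma]=\E x_r^2>m_0$.

\medskip\noindent\emph{Step 2: selecting a candidate with $G_2$.} Give each candidate the score
\[
Y(\xi)=\frac2{\tau d\theta n}\sum_{\{i,j\}\in G_2}\xi_i\xi_j .
\]
Condition on $(X,S,G_1)$. The pairs outside $G_1$ belong to $G_2$ independently, with probabilities $\tau\pi_{ij}+O(n^{-2})$. Since $G_1$ has $O(n)$ edges and $\sum_i\xi_i=0$, the conditional mean of $Y(\xi)$ is $\delta(\xi)^2+O(1/n)$, uniformly in $\xi$.

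The sum in $Y(\xi)$ has independent terms bounded by $4s^2$, and its variance is at most $C(p,d)\,\tau n$. By Bernstein's inequality, for large $n$,
\[
\PP\big(|Y(\xi)-\delta(\xi)^2|>m_0^2/4\ \big|\ X,S,G_1\big)\le2e^{-c_0\tau n},
\]
where $c_0>0$ depends only on $p$, $d$ and $m_0$. Suppose that
\begin{equation}\label{eq:budget}
2q\log2<c_0\tau .
\end{equation}
By a union bound, with high probability every candidate has $|Y(\xi)-\delta(\xi)^2|\le m_0^2/4$. Then the candidate $\hat\xi$ with the largest score has $\delta(\hat\xi)^2\ge m_0^2/2$, and so $|\delta(\hat\xi)|\ge m_0/2$.

\medskip\noindent\emph{Step 3: naming the communities with $G_3$.} Let
\[
Y_3=\frac1n\sum_i\ \sum_{j,k,l\text{ distinct}}\hat\xi_j\hat\xi_k\hat\xi_l\ 1\big\{\{i,j\},\{i,k\},\{i,l\}\in G_3\big\}.
\]
Condition on $(X,S,G_1,G_2)$. The pairs belong to $G_3$ independently, with probabilities $\pi'_{ij}$ that vanish on $G_1\cup G_2$ and equal $\tau\pi_{ij}+O(n^{-2})$ elsewhere. If $d_i$ is the degree of $i$ in $G_1\cup G_2$, then
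\[
\sum_j\pi'_{ij}\hat\xi_j=\tau d\theta\,\sigma_i\,\delta(\hat\xi)+O\big((1+d_i)/n\big).
\]
These sums are bounded, and triples with a repeated index contribute $O(1/n)$. So the conditional mean of $Y_3$ is $(\tau d\theta\,\delta(\hat\xi))^3\,\frac1n\sum_i\sigma_i^3+o(1)$.

Two terms of $Y_3$ are independent unless their stars share an edge. In that case their union is connected, so the expected number of such pairs of stars in $G_3$ is $O(n)$. The conditional variance of $Y_3$ is therefore $O(1/n)$.

Since $\frac1n\sum_i\sigma_i^3\to\kappa>0$, with high probability $\theta Y_3$ has the sign of $\delta(\hat\xi)$. Multiply $\hat\xi$ by this sign, so that $\delta(\hat\xi)\ge m_0/2$ with high probability. Output $T_i=1$ with probability $\frac12+\hat\xi_i/(4s)$. By \eqref{eq:psucc},
\[
\liminf_{n\to\infty}P_{succ}(T)=\liminf_{n\to\infty}\frac{\E\,\delta(\hat\xi)}{4(1-p)}\ge\frac{m_0}8>0 .
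\]

\medskip\noindent\emph{Step 4: choice of the parameters.} Suppose $\lambda>1$. Fix $\tau$ with $\lambda'=(1-2\tau)\lambda>1$. By Lemma~\ref{lem:seed}(i), there is $m_0>0$ such that $m>m_0$ for every $q$. Then take $q$ small enough for \eqref{eq:budget}.

Suppose $p<p^*$. Take $m_0$ from Lemma~\ref{lem:seed}(ii), and set $q=5\tau^2/A$. Since $m_0$ and $c_0$ depend only on $p$ and $d$, we can choose $\tau=\tau(p,d)\le m_0$ so small that $q<1$ and \eqref{eq:budget} holds. If $1-\tau\le\lambda\le1$, then $\theta^2\le1/d$ and $\lambda'\ge1-3\tau$. The lemma gives $m>m_0$, as required.
\end{proof}

\end{document}
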